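\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\bc}{\mathbf c}
\newcommand{\st}{\mathsf t}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}
\title{A Robinson-Schensted Correspondence for Affine Weyl Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We attach two vectors $P(w)$ and $Q(w)$ to each element $w$ of an affine Weyl group of arbitrary type and prove that their fibers are exactly the right and left Kazhdan-Lusztig cells. Lusztig's nilpotent orbit of $w$ can be read from either vector. The vectors are limits of eigenvalues of explicit commuting operators, so the result is an affine counterpart, for equal parameters, of the description of cells conjectured by Bonnaf\'e and Rouquier for finite groups. The proof realizes the Hecke algebra as monodromy and applies Bernstein's inequality for entire functions.
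\end{abstract}
\maketitle

\section{Introduction}

Two permutations lie in the same left Kazhdan-Lusztig cell precisely when the Robinson-Schensted algorithm gives them the same recording tableau, and the shape of that tableau names the two-sided cell. Garfinkle's domino insertion \cite{garfinkle} leads to a similar description for the other classical Weyl groups. Its variants of higher rank, which Pietraho \cite{pietraho} related to one another, appear in the conjectures of \cite{bgil} for unequal parameters. For the affine symmetric group, the corresponding algorithm is due to Shi \cite{shi} (see also \cite{cpy}).

Much less is known for a general affine Weyl group $W$. Lusztig \cite{cells} proved that its two-sided cells are in bijection with the nilpotent orbits of the dual Lie algebra, but the bijection is indirect. Outside type $A$, left cells have been described in low rank and inside particular two-sided cells; \cite{parkinson} contains a recent account. One would like a single rule, free of Kazhdan-Lusztig polynomials, which takes an element of $W$ and returns its right cell, its left cell, and its orbit.

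This paper gives such a rule. We consider commuting self-adjoint operators on $\ell^2(W)$ which depend on a parameter $t>0$. For small $t$ they are nearly diagonal, so their joint eigenvalues are labeled by $W$. Following the eigenvalue labeled $w$ to $t=\infty$ produces a pair of vectors $(P(w),Q(w))$. We show that these behave like a same-shape pair of tableaux: they classify right and left cells, and their common ``shape,'' the spectrum of a Calogero-Sutherland Lax operator, is the Dynkin element of Lusztig's orbit. The rule is spectral rather than an insertion procedure, and we treat equal parameters only.

The idea of describing cells by eigenvalues of Gaudin operators belongs to Bonnaf\'e and Rouquier \cite{br}, who conjectured such a description for finite Coxeter groups. Brochier, Gordon, and White \cite{bgw} proved it for the symmetric group, recovering the Robinson-Schensted algorithm. Infinite sums of reflections like ours were used by Cherednik \cite{elliptic}. After a Fourier transform they lead to the delta-potential systems of \cite{ho} and \cite{eos}, from which we borrow the Bethe ansatz and the link between bound states and tempered modules. The use of asymptotics of Stokes data to reach crystal limits appears in \cite{xu}. The main difficulty in the affine case is that the limit $t\to\infty$ is singular. We avoid studying the monodromy there by proving an inequality, Lemma \ref{lemma:bernstein}, which holds at each finite $t$.

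\section{Definitions and Preliminaries}

\subsection{Gaudin Operators}

Let $\Phi$ be a reduced irreducible root system spanning a Euclidean space $V$, with simple roots $\alpha_1,\dots,\alpha_n$ and Weyl group $W_0$. Let $W=\mathbb Z\Phi^\vee\rtimes W_0$, let $A$ be the open fundamental alcove, and write $\bar w$ for the linear part of $w\in W$. The reflections of $W$ are the maps $s_\beta z=z-\beta(z)\alpha^\vee$, where $\beta(z)=\ip\alpha z+m$ with $\alpha\in\Phi^+$ and $m\in\mathbb Z$. In a sum over $\beta$, the letter $\alpha$ denotes the gradient of $\beta$. Let $\{\delta_w\}$ be the standard basis of $\ell^2(W)$, and put $\kappa=2\pi i$.

\begin{definition}
For $x,y\in A$ and $t>0$, the {\it Gaudin operators} are
\begin{align*}
D\,\delta_w&=\frac{x-wy}{t}\,\delta_w+\sum_\beta\frac{\alpha}{\beta(x)}\,\delta_{s_\beta w},\\
D'\delta_w&=\frac{y-w^{-1}x}{t}\,\delta_w+\sum_\beta\frac{\alpha}{\beta(y)}\,\delta_{ws_\beta}.
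\end{align*}
\end{definition}

These operators are $V$-valued. We write $D_\xi$ for the component along $\xi\in V$ and $D_i$ for the components in an orthonormal basis. Separating the two terms, we write $D=Z/t+B$ and $D'=Z'/t+B'$, and we let $\cF$ be the domain of $|Z|=|Z'|$. Note that $D$ makes sense for all $y\in V$, and $D'$ for all $x\in V$. Interchanging $x$ with $y$ and $w$ with $w^{-1}$ interchanges $D$ and $D'$; we refer to this as {\it symmetry}.

For $f\in\ell^2(W)$, $u\in W_0$, and $\theta\in V$, put
$$\hat f_u(\theta)=\sum_{\bar w=u}f(w)e^{\kappa\ip{wy-x}\theta}.$$
Then $Z$ becomes $-\kappa^{-1}\nabla$. Summing the Fourier series $\sum_m e^{-\kappa mz}/(a+m)$ gives
\begin{equation}\label{eq:fourier}
(\widehat{Bf})_u(\theta)=\sum_{\alpha>0}\alpha\,
\frac{\pi e^{-\pi i(2\lfloor\ip{\alpha^\vee}\theta\rfloor+1)\ip\alpha x}}{\sin\pi\ip\alpha x}\,\hat f_{s_\alpha u}(s_\alpha\theta).
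\end{equation}
Each summand is unchanged when $\alpha$ is replaced by $-\alpha$. The formula shows that $B$ is bounded.

Let $\Omega$ be the Hermitian form for which $\Omega(\delta_u,\delta_w)$ is $1$ if $uw^{-1}$ is a reflection and $0$ otherwise. Put $\omega(x)=\sum_\beta|\alpha|^2/\beta(x)^2$.

\begin{proposition}\label{prop:basis}
Any two components $C,C'$ of $D$ or $D'$ satisfy $\ip{Cf}{C'g}=\ip{C'f}{Cg}$ on $\cF$. As forms on $\cF$,
\begin{equation}\label{eq:H}
H:=\frac{|Z|^2}{2t^2}+\frac\Omega t=\frac{|D|^2-\omega(x)}2=\frac{|D'|^2-\omega(y)}2.
\end{equation}
There is an orthonormal basis of real vectors $f_w(t)\in\cF$, analytic for $t\in[0,\infty)$, such that $f_w(0)=\delta_w$ and
$$Df_w=p_w(t)f_w,\qquad D'f_w=q_w(t)f_w,\qquad Hf_w=E_w(t)f_w.$$
\end{proposition}

\begin{proof}
It suffices to check the identities on the vectors $\delta_w$, where all sums converge absolutely. Passing from $w$ to $s_\beta w=ws_{\beta\circ w}$ changes $Z$ by $\beta(wy)\alpha^\vee$ and $Z'$ by $\beta(x)\bar w^{-1}\alpha^\vee$, and the mean of the two values of $\ip\alpha Z$ is $\beta(x)$. This settles the terms of order $t^{-1}$. Clearly $B$ commutes with $B'$. The coefficient of a nontrivial rotation in $[B_\xi,B_\eta]$ or in $\sum B_i^2$ involves only a finite dihedral group, and it vanishes by Dunkl's identity \cite[(1.7)]{dunkl}. The coefficient of a nontrivial translation involves only parallel roots. It is therefore zero in the commutator, and it is zero in $\sum B_i^2$ because $\sum_m(a+m)^{-1}(a+m+l)^{-1}=0$ for integers $l\ne0$.

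In particular $|\Omega(f,f)|\le \mathrm{const}\,\|Zf\|\|f\|$, so $H$ defines a self-adjoint operator with compact resolvent. Let $Hf=Ef$ and $g_i=D_if$. Testing against the $\delta_w$ shows that $\sum Z_ig_i$ and all $Z_ig_j-Z_jg_i$ are square summable. By Lagrange's identity, $g_i\in\cF$, and by symmetry $D_i'f\in\cF$. For any component $C$ and any $g\in\cF$ we now have
$$\sum\ip{D_jCf}{D_jg}=\sum\ip{CD_jf}{D_jg}=\sum\ip{D_j^2f}{Cg}=(2E+\omega(x))\ip{Cf}g.$$
Thus the components act on each eigenspace of $H$ as commuting symmetric matrices.

The family $t^2H$, for $t\in\mathbb R$, is analytic of type (B). It therefore has an analytic orthonormal eigenbasis \cite[VII, (3.9) and (4.22)]{kato}. Group together the finitely many vectors whose eigenvalues agree identically, and diagonalize $tD$ and $tD'$ analytically on their span by Rellich's theorem. At $t=0$ the resulting vectors are joint eigenvectors of $Z$, hence are the $\pm\delta_w$.
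\end{proof}

So $p_w(t)$ is the analytic continuation of the joint eigenvalue of $D$ which is close to $(x-wy)/t$ for small $t$. Since $d(tp_w)/dt=\ip{f_w}{Bf_w}$, there is a constant $C_0$ with
\begin{equation}\label{eq:lip}
|p_w|\le|x-wy|/t+C_0,\qquad |t\dot p_w|\le|p_w|+C_0.
\end{equation}
The joint eigenvalues of $Z$ are simple and isolated, so $f_w$ is analytic in $(t,x,y)$ near $t=0$. As $B$ and $\Omega$ have zero diagonal,
\begin{equation}\label{eq:small}
tp_w=x-wy+O(t^2),\qquad t^2E_w=\tfrac12|x-wy|^2+O(t^2).
\end{equation}

\subsection{Shapes}

Let $W_0$ act on the space $\mathcal E$ of functions of $g\in W_0$ by right translation. For $\gamma\in\mathbb Z\Phi$, let $Y^\gamma$ be multiplication by $e^{\kappa\ip{g\gamma}x}$. For $p\in V_{\mathbb C}$, the {\it Lax operators} on $\mathcal E$ are
$$L_\eta=\ip p{g\eta}-\kappa\sum_{\alpha>0}\ip\alpha\eta(Y^\alpha-1)^{-1}s_\alpha\qquad(\eta\in V).$$
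They are the classical limits of Cherednik's operators (\cite{daha}; see also \cite{chalykh}), and they commute. Let $\vartheta$ be the highest short root. Put $\alpha_0=-\vartheta$, $r_0=Y^{-\vartheta}s_\vartheta$, and $r_j=s_{\alpha_j}$ for $j>0$. Conjugating term by term gives the usual relations
\begin{equation}\label{eq:cross}
r_jL_\eta-L_{s_{\alpha_j}\eta}\,r_j=\kappa\ip{\alpha_j}\eta\qquad(0\le j\le n).
\end{equation}
Invariant polynomials in $L$ therefore commute with all $r_j$. For generic $x$ the $r_j$ act irreducibly, so these polynomials act by scalars, and by continuity they do so for all $x\in A$.

\begin{definition}
The {\it shape} $\lambda_x(p)$ of $p$ is the $W_0$-orbit in $V_{\mathbb C}$ which contains the joint eigenvalues, or {\it weights}, of $L$.
\end{definition}

The off-diagonal part of $L$ does not depend on $p$. Hence the polynomial map $\lambda_x:V_{\mathbb C}\to V_{\mathbb C}/W_0$ is proper, and its fibers are finite.

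\subsection{Cells}

Let $\cH$ be the Hecke algebra of $W$, with $(T_s-v)(T_s+v^{-1})=0$ and Kazhdan-Lusztig basis $c_w\in T_w+\sum v^{-1}\mathbb Z[v^{-1}]T_u$. For real $v\ge1$ it acts on $\ell^2(W)$ by left multiplication, with $\delta_w=T_w$, and $\|b\|$ denotes the operator norm of $b\in\cH$. The elements $\epsilon_s=c_s/(v+v^{-1})$ are orthogonal projections which generate $\cH$. The identity is maximal for $\le_{LR}$.

Let $G$ be the simply connected complex group with roots $\Phi^\vee$. For a nilpotent orbit $\cO$ in its Lie algebra, choose an $\mathfrak{sl}_2$-triple with neutral element $h\in V$, and let $F$ be the centralizer of the triple. Let $\sigma_\cO$ be the $F$-invariant part of the cohomology of the Springer fiber, with $W_0$ acting on $H^0$ by the sign character.

We use the following results. Items (C2) and (C4) concern the extended affine Weyl group, which has the same distinguished involutions and whose cells meet $W$ in the cells of $W$. We work with the extended algebras in this subsection when we apply them.

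\begin{enumerate}
\item[(C1)] (\cite[II]{cells}, \cite[Ch.~18]{unequal}) A two-sided cell $\bc$ with $a$-value $a$ has a ring $J_\bc$ with basis $\{\st_w\}_{w\in\bc}$ and nonnegative structure constants. Its unit is a sum of orthogonal idempotents $\st_d$, one for each right cell. If $u\sim_Lw$, then $\st_u$ occurs in some $\st_z\st_w$. The action of $\cH$ on the cell module of $\bc$ is left multiplication through a homomorphism $\phi_\bc:\cH\to J_\bc[v^{\pm1}]$. We have $\phi_\bc(c_z)=0$ unless $\bc\le_{LR}z$, and $\phi_\bc(c_z)=v^a(\st_z+O(v^{-1}))$ for $z\in\bc$.

\item[(C2)] (\cite[III, IV]{cells}, \cite{kl}) There is a bijection $\cO\mapsto\bc_\cO$ onto the two-sided cells, each of which meets a finite standard parabolic subgroup. The simple modules of $J_{\bc_\cO}$ are labeled $E(s,\rho)$ with $s\in F$ semisimple, and the Bernstein center of $\cH$ acts on $E(s,\rho)$ by evaluation at $sv^h$. The ring $J_{\bc_\cO}$ is a finite module over this center specialized at $v=1$. For $v>1$, the irreducible tempered $\cH$-modules are the $E(s,\rho)$ with $s$ compact. At $v=1$, the module $E_\cO=E(1,\mathrm{triv})$ restricts to $\sigma_\cO$ on $W_0$.

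\item[(C3)] (\cite{bez2}) If $\bc_{\cO'}<_{LR}\bc_\cO$, then $\cO'$ lies in the boundary of $\cO$. In particular $|h'|<|h|$.

\item[(C4)] (\cite{lx}, \cite{bez1}) Exactly one distinguished involution $d_0\in\bc_\cO$ has no descent in $W_0$. The based ring $\st_{d_0}J_{\bc_\cO}\st_{d_0}$ is the representation ring of $F$. The central element of $\cH$ attached to a representation $N$ of $G$ acts on it by $\sum_i(-v)^i[N_i]$, where the $N_i$ are the eigenspaces of $h$.

\item[(C5)] (\cite{kl}, \cite{graded}, \cite{bm}) Let $\mathbb H$ be the graded Hecke algebra, generated by $W_0$ and commuting elements $\ell_\eta$ with $s_{\alpha_j}\ell_\eta-\ell_{s_{\alpha_j}\eta}s_{\alpha_j}=\ip{\alpha_j}\eta$ for $j>0$. Then $\sigma_\cO$ is an irreducible $\mathbb H$-module. Its weights lie in $W_0h/2$ and are nonpositive on the dominant chamber. It has a $W_0$-invariant inner product for which the operators $\ell_\eta-\frac12\sum_{\alpha>0}\ip\alpha\eta s_\alpha$ are skew-adjoint.
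\end{enumerate}

The coefficients of the affine Knizhnik-Zamolodchikov connection,
$$K_\eta=\kappa\ell_\eta+\pi\sum_{\alpha>0}\ip\alpha\eta(\cot\pi\ip\alpha x-i)s_\alpha,$$
commute \cite{daha}. By (C5) they are self-adjoint on $\sigma_\cO$.

\begin{definition}
Let $\Sigma_\cO(x)\subset V$ be the joint spectrum of the $K_\eta$ on $\sigma_\cO$.
\end{definition}

This finite set will replace the set of standard tableaux of a given shape.

\begin{proposition}\label{prop:count}
The set $\Sigma_\cO(x)$ has $\dim\sigma_\cO$ elements. For each $p\in\Sigma_\cO(x)$, the module $\sigma_\cO$ embeds in $\mathcal E$ with $\kappa\ell_\eta$ acting as $L_\eta$, so $\lambda_x(p)=\pi iW_0h$. Moreover $\st_dE_\cO\ne0$ for each distinguished involution $d\in\bc_\cO$, so $\bc_\cO$ contains at most $|\Sigma_\cO(x)|$ right cells.
\end{proposition}

\begin{proof}
A $W_0$-map $\sigma_\cO\to\mathcal E$ sends $e$ to $g\mapsto m(ge)$ for a linear form $m$. By \eqref{eq:cross}, it intertwines $\kappa\ell$ with $L$ if it does so after evaluation at $g=1$, that is, if $mK_\eta=\ip p\eta m$ for all $\eta$. The space of such maps has dimension at most one, since $\sigma_\cO$ is generated by a sign vector and the sign character occurs once in $\mathcal E$. This proves the first two assertions.

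If $\st_{d_0}E_\cO=0$, then $E_\cO$ is spanned by the images of the $c_s$ with $s\in W_0$. This is impossible, because $\sigma_\cO$ contains the sign character. Comparing (C2) with (C4) shows that the representation ring of $F$ acts on $\st_{d_0}E_\cO$ by evaluation at $(-1)^h$.

Given $d$, choose $z\in W$ with $d\sim_Rz\sim_Ld_0$, and let $\st_u$ occur in the nonzero product $\st_{z^{-1}}\st_z$. The corresponding representation of $F$ occurs in some $N_i$, and $N$ has weights in $\mathbb Z\Phi^\vee$ because $u\in W$. The automorphism $v\mapsto-v$, $T_s\mapsto-T_s$ fixes the central element of $N$. It shows first that $u$ and $d_0$ both have length congruent to $a$ modulo $2$, and then that $i$ is even. So $\st_{z^{-1}}\st_z$ acts on $\st_{d_0}E_\cO$ by a positive integer. Since $\st_z=\st_d\st_z$, we get $\st_dE_\cO\neq0$.
\end{proof}

We say that $b\in\cH$ has {\it degree at most $m$} if it is a polynomial of degree at most $m$ in the $\epsilon_s$.

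\begin{proposition}\label{prop:b}
If $u\sim_Lw$, there are elements $b_v\in\cH$ of degree bounded independently of $v$ such that, as $v\to\infty$, the norm $\|b_v\|$ stays bounded and $\ip{\delta_u}{b_v\delta_w}$ has a nonzero limit.
\end{proposition}

\begin{proof}
Let $w\in\bc=\bc_\cO$, and choose $z$ so that $\st_u$ occurs in $\st_z\st_w$. A suitable positive multiple $\gamma\in\mathbb Z\Phi^\vee$ of $h$ is a character of the centralizer of $h$ in $G$. Since $h$ is orthogonal to the Lie algebra of $F$, we may assume that $\gamma$ is trivial on $F$. Let $\zeta$ be $v^{-\ip\gamma h}$ times the central element attached to the orbit sum of $\gamma$.

On every $E(s,\rho)$ belonging to $\bc$, the element $\zeta$ acts by $1+O(v^{-1})$. The radical of $\mathbb C\otimes J_\bc$ is nilpotent by (C2), and it is zero because the trace form of $J_\bc$ is positive definite. Hence $\phi_\bc(\zeta)=1+O(v^{-1})$.

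Put $b_v=v^{-a}c_z\zeta^m$. Its norm is at most the supremum of its norms on irreducible tempered modules. By (C1) we need only consider cells $\bc'\le_{LR}\bc$. If $\bc'\ne\bc$, then $\zeta=O(v^{-1})$ by (C3), while $\|c_z\|$ grows polynomially. So these norms are bounded once $m$ is large.

On a tempered module belonging to $\bc$, the square of the norm is an eigenvalue of $\phi_\bc(b_v^*b_v)\in J_\bc[v^{-1}]$. By (C2), this element satisfies a monic equation whose coefficients are polynomials in $v^{-1}$ and in characters of $G$ evaluated at $s$. Since $s$ is compact, the eigenvalues are uniformly bounded.

It follows that the coefficients of $b_vc_w$ in the Kazhdan-Lusztig basis stay bounded. By (C1), $\ip{\delta_u}{b_v\delta_w}$ tends to the coefficient of $\st_u$ in $\st_z\st_w$.
\end{proof}

\section{A Spectral Correspondence}

The vectors $p_w(t)$ and $q_w(t)$ were defined from the reflections of $W$ alone, and for small $t$ either one determines $w$. We now show that in the limit $t\to\infty$ they retain exactly its right and left cells.

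\subsection{Main Theorem}

\begin{theorem}\label{theorem:main}
Fix $x,y\in A$. For every $w\in W$, the limits
$$P(w)=\lim_{t\to\infty}p_w(t)\qquad\text{and}\qquad Q(w)=\lim_{t\to\infty}q_w(t)$$
exist, and they have the following properties.
\begin{enumerate}
\item We have $u\sim_Rw$ if and only if $P(u)=P(w)$, and $u\sim_Lw$ if and only if $Q(u)=Q(w)$.
\item We have $w\in\bc_\cO$ if and only if $\lambda_x(P(w))=\pi iW_0h$, and likewise for $\lambda_y(Q(w))$.
\item The maps $P$ and $Q$ identify the right and left cells in $\bc_\cO$ with the points of $\Sigma_\cO(x)$ and $\Sigma_\cO(y)$, respectively.
\end{enumerate}
\end{theorem}

The theorem rests on three lemmas, which we prove in the next three subsections.

\begin{lemma}\label{lemma:limits}
The limits exist and satisfy $\lambda_y(Q(w))=-\lambda_x(P(w))$. Every point of $\Sigma_\cO(x)$ is a value of $P$.
\end{lemma}

\begin{lemma}\label{lemma:main}
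If $u\sim_Lw$, then $q_u(t)-q_w(t)=O(1/t)$.
\end{lemma}

\begin{lemma}\label{lemma:orbit}
Every point of $\Sigma_\cO(y)$ equals $Q(w)$ for some $w\le_{LR}\bc_\cO$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{theorem:main}]
By Lemma \ref{lemma:main} and symmetry, $P$ is constant on right cells. By Lemma \ref{lemma:limits}, its image contains the sets $\Sigma_\cO(x)$, which are disjoint because their shapes differ. By Proposition \ref{prop:count}, there are at most $\sum_\cO|\Sigma_\cO(x)|$ right cells. So $P$ induces a bijection from the right cells onto $\bigsqcup_\cO\Sigma_\cO(x)$. Together with symmetry, this proves (1).

By Lemma \ref{lemma:limits}, the shape of $P(w)$ is constant on left cells as well as on right cells, hence on two-sided cells. It takes all the values $\pi iW_0h$, each of which is stable under negation, and there are as many of these as there are two-sided cells. So for each $\cO$ a unique two-sided cell $\bc'_\cO$ has shape $\pi iW_0h$. Lemma \ref{lemma:orbit} gives $\bc'_\cO\le_{LR}\bc_\cO$. A permutation of a finite poset which moves every element weakly down is the identity. This proves (2) and (3).
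\end{proof}

\begin{example}
Let $W$ be generated by the reflections of $\mathbb R$ in the integers, so that $\alpha=1$ and $A=(0,1)$. Then
$$L=\begin{pmatrix}p&-\pi(\cot\pi x-i)\\ \pi(\cot\pi x+i)&-p\end{pmatrix},\qquad L^2=p^2-\frac{\pi^2}{\sin^2\pi x}.$$
The identity has $P=-\pi\cot\pi x$, whose shape $\{\pm\pi i\}$ is that of the regular orbit. The remaining elements form two right cells, according to their first letter. On these $P$ takes the values $\pm\pi/\sin\pi x$, whose shape $\{0\}$ is that of the zero orbit.
\end{example}

\subsection{Technical Lemmas}

We begin by solving the eigenvalue equation. Let $A^\vee$ be the alcove on which $0<\ip{\alpha^\vee}\theta<1$ for all $\alpha>0$. Let $\tau_0,\dots,\tau_n$ be the reflections in its walls; they generate $\mathbb Z\Phi\rtimes W_0$. Given $f\in\cF$, define a function $\Psi:A^\vee\to\mathcal E\otimes\mathbb C^{W_0}$ by
$$\Psi(\theta)(g,u)=\hat f_{gu}(g\theta).$$
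By \eqref{eq:fourier}, the equation $Df=pf$ becomes $\partial_\eta\Psi=-\kappa tL_\eta\Psi$, so that
\begin{equation}\label{eq:psi}
\Psi(\theta)=\exp(-\kappa tL_\theta)\Psi_0.
\end{equation}
We use this formula to extend $\Psi$ to $V$. If $f\ne0$, then $\Psi_0\ne0$, since the $\hat f_u$ are quasi-periodic.

The $\hat f_u$ have locally square-integrable gradients, so they do not jump across walls. On the $j$th wall of $A^\vee$ this gives
\begin{equation}\label{eq:wall}
r_j\Psi(\theta)=\iota_j\Psi(\theta).
\end{equation}
Here $\iota_j$ acts on the second tensor factor, by $(\iota_j\varphi)(u)=\varphi(s_{\alpha_j}u)$ for $j>0$ and $(\iota_0\varphi)(u)=e^{\kappa\ip{uy}\vartheta}\varphi(s_\vartheta u)$.

For $\mu\in V_{\mathbb C}$, put $\Phi_\mu=\{\alpha\in\Phi:\ip{\alpha^\vee}\mu\in\{0,\pm\kappa\}\}$. Suppose $\mu\in\lambda_x(p^*)$. For $p$ near $p^*$, let $\mu(p)$ denote a point of $\lambda_x(p)$ near $\mu$. It is unique up to the stabilizer of $\mu$, so $\ip{\mu(p)}\gamma$ is well defined and continuous whenever $\gamma\perp\Phi_\mu$.

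\begin{lemma}\label{lemma:bethe}
Let $p^*\in V$ and $\mu\in\lambda_x(p^*)$, and let $\gamma\in\mathbb Z\Phi$ be orthogonal to $\Phi_\mu$. There are a neighborhood of $p^*$ and a finite union $\Delta$ of disjoint closed discs in $\mathbb C\setminus\{0\}$ with the following property. If $p$ lies in this neighborhood and is a joint eigenvalue of $D$ for some $t$, then
$$\exp(-\kappa t\ip{\mu(p)}\gamma)\in\Delta.$$
\end{lemma}

\begin{proof}
By \eqref{eq:cross}, the intertwiners $R_j=L_{\alpha_j^\vee}r_j-\kappa$ satisfy
$$R_jL_\eta=L_{s_{\alpha_j}\eta}R_j,\qquad R_j^2=\kappa^2-L_{\alpha_j^\vee}^2.$$
Equations \eqref{eq:psi} and \eqref{eq:wall} give
$$R_j\Psi(\theta)=(L_{\alpha_j^\vee}\iota_j-\kappa)\Psi(\tau_j\theta),$$
first on the $j$th wall and then for all $\theta$. Iterating along a reduced word for the translation by $\gamma$ yields
$$R\,\Psi_0=R'\exp(-\kappa tL_\gamma)\Psi_0.$$
Here $R$ is the product of the intertwiners, and $R'$ is a product of factors $L_{\alpha^\vee}\iota_j-\kappa$ with $\ip{\alpha^\vee}\gamma\ne0$. Both commute with $L$, are continuous in $p$, and do not depend on $t$.

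None of these roots $\alpha$ lies in $\Phi_\mu$. So for $p$ near $p^*$, both $R$ and $R'$ are invertible on the sum of the generalized weight spaces with weights near $\mu$. If $\Psi_0$ has a nonzero component there, then $\exp(-\kappa t\ip{\mu(p)}\gamma)$ is an eigenvalue of $R'^{-1}R$ on that space. It is therefore close to one of finitely many nonzero numbers. In general $\Psi_0$ has a nonzero component with weights near $g\mu$ for some $g\in W_0$, and we apply the same argument to $g\mu$ and $g\gamma$.
\end{proof}

Let $\Pi$ be the set of $p\in V$ such that each $\mu\in\lambda_x(p)$ lies in $i\mathbb R\Phi_\mu$. Such a $\mu$ is determined by $\Phi_\mu$ and its values on $\Phi_\mu^\vee$. Since $\lambda_x$ has finite fibers, $\Pi$ is finite.

\begin{lemma}\label{lemma:trap}
Each $p_w(t)$ converges to a point $P(w)\in\Pi$. Suppose that $t_m\to\infty$ and $p_{w_m}(t_m)\to p$, where $\lambda_x(p)\subset iV$. Then $P(w_m)=p$ for all large $m$.
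\end{lemma}

\begin{proof}
Suppose that $t_m\to\infty$ and that $p_{w_m}(t_m)$ is bounded. By \eqref{eq:lip}, a subsequence of the functions $r\mapsto p_{w_m}(t_me^r)$ converges locally uniformly on $\mathbb R$. Call the limit $p(r)$ a {\it trajectory}.

Fix $r_0$, and let $\mu$ and $\gamma$ be as in Lemma \ref{lemma:bethe} for $p^*=p(r_0)$. For large $m$ and $r$ near $r_0$, the exponential in that lemma stays in a single disc. So its logarithm has bounded real part and bounded oscillation. Dividing by $t_m$, we find that $\im\ip\mu\gamma=0$ and that $e^r\ip{\mu(p(r))}\gamma$ is constant near $r_0$. By linearity, both statements hold for every $\gamma\in V$ orthogonal to $\Phi_\mu$.

The first statement says that $\im\mu\in\mathbb R\Phi_\mu$. The second, with $\gamma=\re\mu$, shows that the continuous function $e^r|\re\lambda_x(p(r))|$ has a local minimum at $r_0$. As $r_0$ is arbitrary, this function is constant. The constant is zero if the trajectory is bounded for $r\le0$, or if it passes through a point of imaginary shape. In either case the trajectory lies in $\Pi$.

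For fixed $w$, every trajectory is bounded by \eqref{eq:lip}. So the connected set of limit points of $p_w(t)$ lies in $\Pi$, and it is a single point.

For the second assertion, choose a closed ball about $p$ which contains no other point of $\Pi$. If $P(w_m)\ne p$ for infinitely many $m$, let $t'_m>t_m$ be the first time at which $p_{w_m}$ reaches the boundary of the ball. A trajectory formed from the $t'_m$ has $p(0)\notin\Pi$. But it either passes through $p$ or stays in the ball for all $r\le0$, which is a contradiction.
\end{proof}

\begin{lemma}\label{lemma:quasi}
Let $p\in\Sigma_\cO(x)$ and $y\in V$. There are unit vectors $f^t\in\cF$ with $\|(D-p)f^t\|\to0$ as $t\to\infty$. Suppose further that $y$ is fixed by a finite subgroup $W_I\subset W$, and that a central idempotent $\epsilon\in\mathbb R[W_I]$ acts nontrivially on $\sigma_\cO$ through $w\mapsto\bar w$. Then we can arrange that $f^t\epsilon=f^t$.
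\end{lemma}

\begin{proof}
Embed $\sigma_\cO$ in $\mathcal E$ by Proposition \ref{prop:count}. Choose a nonzero $\Psi_0\in\sigma_\cO\otimes\mathbb C^{W_0}$ which is fixed by $r_j\iota_j$ for all $j>0$. The function \eqref{eq:psi} is then $\exp(4\pi^2t\ell_\theta)\Psi_0$. It satisfies \eqref{eq:wall} on the walls of the dominant chamber, and by (C5) it grows at most polynomially on that chamber.

Put $\varphi_{gu}(g\theta)=\Psi(\theta)(g,u)$ for dominant $\theta$. This defines a continuous function which solves the eigenvalue equation in a fixed neighborhood of $0$. It has the form $\varphi(\theta)=\varphi^1(t\theta)$, where $\varphi^1$ does not depend on $t$.

By polynomial growth, there are arbitrarily large $r$ for which the $L^2$-norm of $\varphi^1$ on the ball of radius $2r$ is at most a fixed multiple of its norm on the ball of radius $r$. Cut $\varphi$ off between the radii $r/t$ and $2r/t$, and extend it quasi-periodically. For large $t$ this gives a vector $f$ with $\|(D-p)f\|\le\mathrm{const}\,\|f\|/r$.

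Right multiplication by $W_I$ acts by right translation on the index $u$. Under this action the space of admissible $\Psi_0$ is a copy of $\sigma_\cO$, so we may choose $\Psi_0$ in the image of $\epsilon$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemma:limits}]
The limits exist by Lemma \ref{lemma:trap} and symmetry. If $p\in\Sigma_\cO(x)$, then Lemma \ref{lemma:quasi} shows that the distance from $p$ to the joint spectrum of $D$ tends to zero. By Lemma \ref{lemma:trap}, $p$ is a value of $P$.

By \eqref{eq:psi}, the transform $\hat f_w$ is an exponential polynomial on each alcove, with exponents in $-\kappa t\lambda_x(p_w)$. The transform adapted to $D'$ has components $\theta\mapsto(\hat f_w)_u(-u\theta)$. Comparing exponents gives $\lambda_y(q_w)=-\lambda_x(p_w)$.
\end{proof}

\subsection{Monodromy and Left Cells}

We next bring in the Hecke algebra in order to prove Lemma \ref{lemma:main}. Fix $k>0$, put $v=e^{\pi k}$, and consider the system
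\begin{equation}\label{eq:kz}
\partial_t\psi=-ikH\psi,\qquad\nabla_x\psi=ikD\psi,\qquad\nabla_y\psi=ikD'\psi.
\end{equation}
The first expression in \eqref{eq:H} defines $H$ for all $x,y\in V$, with constant form domain $\cF$. By \cite{kisynski}, the first equation has a unitary propagator $U(t,\tau)$. Solutions with initial value in $\cF$ are continuous in $\cF$ and continuously differentiable in its dual.

Along a segment in $A$ with direction $\xi$, the operator $D_\xi$ is a fixed diagonal operator plus a smooth bounded one. So the Dyson series gives a unitary propagator $X(x',x)$ for the second equation. The same holds for the third.

\begin{lemma}\label{lemma:M}
The formula
$$M\delta_w=\lim_{\tau\to0}e^{ik|x-wy|^2/2\tau}\,U(t,\tau)\delta_w$$
defines a unitary operator $M=M(t,x,y)$, which is transported by the propagators of all three equations \eqref{eq:kz}.
\end{lemma}

\begin{proof}
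For solutions $\varphi,\psi$ of the first equation with values in $\cF$, we have
\begin{equation}\label{eq:heis}
\frac d{dt}\ip\varphi{D_\xi\psi}=-\frac1{t^2}\ip\varphi{Z_\xi\psi},\qquad
\frac d{dt}\ip\psi{t^2H\psi}=\Omega(\psi,\psi).
\end{equation}
To see this, insert the factor $(1+\varepsilon|D|^2)^{-1}$. The resulting operators commute with $H$, so only their explicit dependence on $t$ contributes. In the first identity, the derivative of the inserted factor contributes $O(\varepsilon^{1/2})$, and we let $\varepsilon\to0$. The second is the usual energy identity. By Gronwall's inequality, it shows that $\|Z\psi(t)\|$ stays bounded as $t\to0$.

By \eqref{eq:small}, we can choose $S_w$ with $\dot S_w=-E_w$ and $S_w=|x-wy|^2/2t+O(t)$. The $\tau$-derivative of $U(t,\tau)e^{ikS_w(\tau)}f_w(\tau)$ has norm $\|\dot f_w(\tau)\|$, which is bounded near $0$. So the limit exists and $M$ is an isometry.

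A solution $\psi(\tau)$ with values in $\cF$ stays in a compact subset of $\ell^2(W)$ as $\tau\to0$. Hence
$$\sum_w|\ip{M\delta_w}{\psi(t)}|^2=\lim_{\tau\to0}\sum_w|\ip{\delta_w}{\psi(\tau)}|^2=\|\psi\|^2,$$
and $M$ is unitary.

The derivative of $H$ with respect to $x$ in the direction $\xi$ is $Z_\xi/t^2$. Duhamel's formula and \eqref{eq:heis} therefore give, on $\cF$,
$$\partial_\xi U(t,\tau)=ik\big(D_\xi(t)U(t,\tau)-U(t,\tau)D_\xi(\tau)\big).$$
By \eqref{eq:small}, and since $\partial_\xi f_w(\tau)=O(\tau)$, the vector $e^{ik|x-wy|^2/2\tau}U(t,\tau)f_w(\tau)$ satisfies the second equation of \eqref{eq:kz} up to an error $O(\tau)$. Letting $\tau\to0$ gives $M(x')=X(x',x)M(x)$. The third equation follows by symmetry.
\end{proof}

The next statement is a form of the adiabatic theorem.

\begin{lemma}\label{lemma:adiabatic}
For fixed $t$, $x$, $y$, and $w$, we have $|\ip{f_w(t)}{M\delta_w}|\to1$ as $k\to\infty$.
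\end{lemma}

\begin{proof}
Put $a_u(\tau)=\ip{e^{ikS_u}f_u}{M(\tau)\delta_w}$. Then $|a_u|\le1$, $|\dot a_u|\le\|\dot f_u\|$, and
$$a_w(t)=1+\int_0^t\sum_u\ip{\dot f_w}{f_u}e^{ik(S_u-S_w)}a_u\,d\tau.$$
By the Cauchy-Schwarz inequality and dominated convergence, we may truncate the sum with an error which is small uniformly in $k$. If the analytic functions $E_u$ and $E_w$ differ, integration by parts away from the zeros of $E_u-E_w$ shows that the $u$th term tends to zero.

It remains to see that $\ip{\dot f_w}{f_u}=0$ when $E_u=E_w$ identically. This is clear for $u=w$. Otherwise, differentiate with respect to $x$ the identity stating that $D_\eta$ commutes with a resolvent of $H$, and take the matrix entry between $f_u$ and $f_w$. This gives $\ip{p_u-p_w}\eta\ip{f_u}{Z_\xi f_w}=0$. Differentiating $Df_w=p_wf_w$ with respect to $t$ gives
$$(p_w-p_u)\ip{f_u}{\dot f_w}=-t^{-2}\ip{f_u}{Zf_w}.$$
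Since $p_u\neq p_w$ outside a discrete set of $t$, the claim follows.
\end{proof}

For each simple reflection $s$ of $W$, fix a point $x_s$ in the interior of the corresponding wall of $A$. Let $e_s=(1+s)/2$, where $s$ acts on $\ell^2(W)$ by left translation.

\begin{lemma}\label{lemma:wall}
As $x\in A$ tends to $x_s$, the operator $M^{-1}e_sM$ converges strongly to $\epsilon_s$.
\end{lemma}

\begin{proof}
Fix $w<sw$. At $(\tau,x)=(0,x_s)$, the form $|\tau D'-(y-w^{-1}x_s)|^2$ has the isolated eigenvalue $0$, with eigenvectors $\delta_w$ and $\delta_{sw}$. Its nearby spectral subspace is a plane which is analytic in $(\tau,x)$ and stable under $H$. Project $\delta_w$ and $\delta_{sw}$ to this plane and orthonormalize. In the resulting analytic frame, the first equation of \eqref{eq:kz} has matrix
$$\frac1{2\tau^2}\begin{pmatrix}|x-wy|^2&0\\0&|x-swy|^2\end{pmatrix}+\frac1\tau\begin{pmatrix}0&1\\1&0\end{pmatrix}$$
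up to errors, including the motion of the frame, which are bounded uniformly for $x$ near $x_s$. So on the span of $\delta_w$ and $\delta_{sw}$, the operator $M(\tau)$ agrees up to $O(\tau)$ with the corresponding operator for this two-dimensional system.

Put $d=(|x-swy|^2-|x-wy|^2)/4$, which is positive and tends to $0$ as $x\to x_s$. After removing a scalar phase and setting $z=kd/\tau$, the system becomes
$$a_1'=-ia_1+ika_2/z,\qquad a_2'=ia_2+ika_1/z.$$
One solution is given by the Bessel functions
$$a_1+a_2=z^{1/2}J_{ik-1/2}(z),\qquad a_1-a_2=-iz^{1/2}J_{ik+1/2}(z).$$
As $z\to\infty$, it is asymptotic to a multiple of $(e^{-\pi k/2}e^{-iz},e^{\pi k/2}e^{iz})$. It therefore corresponds to the vector $c=v^{-1}\delta_w+\delta_{sw}=c_sT_w$. As $z\to0$, we have $a_1-a_2\to0$. Hence
$$\limsup_{x\to x_s}\|(1-e_s)M(\tau)c\|=O(\tau).$$

By Duhamel's formula, $U(t,\tau)$ converges strongly as $x\to x_s$, and the limit commutes with $s$. So the same estimate holds with $M(t)$ in place of $M(\tau)$. As $\tau$ is arbitrary, $(1-e_s)M(t)c\to0$. Since the two-dimensional system is unitary, we likewise get $e_sM(t)c'\to0$ for the vector $c'$ orthogonal to $c$ in the span of $\delta_w$ and $\delta_{sw}$. As $w$ varies, the vectors $c$ and $c'$ span the image and the kernel of $\epsilon_s$.
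\end{proof}

We can now prove the central estimate. Its constant does not depend on $v$, and it involves $b$ only through its degree and its norm.

\begin{lemma}\label{lemma:bernstein}
If $b\in\cH$ has degree at most $m$, then
$$|q_u(t)-q_w(t)|\;|\ip{f_u}{MbM^{-1}f_w}|\le\frac{2m\diam A}{t}\,\|b\|.$$
\end{lemma}

\begin{proof}
Fix $t$ and $x$, and let $y$ vary in $V_{\mathbb C}$. The operator $D$ depends on $y$ only through the bounded diagonal term $-\bar wy/t$. So $X=X(x',x)$ and its inverse are entire in $y$, with norms at most $\exp(k|\im y|\diam A/t)$.

Let $x'$ tend to $x_s$. For $y\in A$, Lemmas \ref{lemma:M} and \ref{lemma:wall} show that $X^{-1}e_sX$ converges to $M\epsilon_sM^{-1}$. By Vitali's theorem, it converges weakly for all $y$ to an entire function $\epsilon_s(y)$, of norm at most $\exp(2k|\im y|\diam A/t)$. Substitute these functions into a polynomial expression for $b$. We obtain an entire function $b(y)$ of exponential type at most $2mk\diam A/t$, equal to $MbM^{-1}$ on $A$.

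Replacing $y$ by $gy$ with $g\in W$ conjugates $D$ by a right translation, which commutes with every $e_s$. Hence $\|b(y)\|=\|b\|$ on every alcove, and by continuity on all of $V$.

Bernstein's inequality \cite[(11.1.2)]{boas} states that an entire function of exponential type $\rho$ which is bounded by $C$ on the real line has derivative bounded by $\rho C$ there. Applied to matrix entries along real lines, it gives
$$\|\partial_\eta b(y)\|\le\frac{2mk\diam A}t\,|\eta|\,\|b\|.$$
On the other hand, by the third equation of \eqref{eq:kz},
$$\ip{f_u}{\partial_\eta b(y)f_w}=ik\ip{q_u-q_w}\eta\ip{f_u}{b(y)f_w}.$$
The factor $k$ cancels, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemma:main}]
Apply Lemma \ref{lemma:bernstein} to the elements $b_v$ of Proposition \ref{prop:b}, and let $k\to\infty$ with $t$ fixed. The norms $\|b_v\|$ are bounded. So by Lemma \ref{lemma:adiabatic}, $|\ip{f_u}{Mb_vM^{-1}f_w}|$ has the same nonzero limit as $|\ip{\delta_u}{b_v\delta_w}|$. This limit, the degree of $b_v$, and the bound on its norm are all independent of $t$.
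\end{proof}

\subsection{Nilpotent Orbits}

It remains to match shapes with Lusztig's bijection. We do this by moving $x$ toward a face of the alcove.

\begin{proof}[Proof of Lemma \ref{lemma:orbit}]
By (C2), $\bc_\cO$ meets a finite standard parabolic subgroup $W_I$, so it contains a distinguished involution $d\in W_I$. The $c_u$ with $u\in W_I$ and $u\le_{LR}\bc_\cO$ span an ideal in the Hecke algebra of $W_I$. Let $\epsilon(v)$ be its unit, a central idempotent which is continuous for $v\ge1$. As $v\to\infty$, it converges to the projection onto the span of certain $\delta_w$, all with $w\le_{LR}\bc_\cO$.

By Proposition \ref{prop:count} and (C1), $c_d$ acts nontrivially on $E_\cO$ for large $v$. So does $\epsilon(v)$, and by continuity of its rank so does $\epsilon(1)$. At $v=1$ the translations act unipotently on $E_\cO$. Hence $\epsilon(1)$ acts nontrivially on $\sigma_\cO$ through $w\mapsto\bar w$.

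Choose $x_I\in\overline A$ with stabilizer $W_I$, and put $x_r=x_I+r(x-x_I)$. We claim that for fixed $k$ and $t$,
\begin{equation}\label{eq:face}
M(x_r)\,\epsilon(v)\,M(x_r)^{-1}\to\epsilon(1)\quad\text{strongly as }r\to0.
\end{equation}
For $s\in I$, the operator $M(x_r)\epsilon_sM(x_r)^{-1}$ is the limit of $X^{-1}e_sX$ along the segment from $x_r$ to $x_I+r(x_s-x_I)$. Let $B_I$ be the part of $B$ coming from reflections in $W_I$. The segment has length $O(r)$, and $B-B_I$ is bounded near $x_I$. So replacing $D$ by $B_I$ changes the result by $O(r)$ on each finitely supported vector.

With $B_I$ in place of $D$, the limit is an element $\epsilon_s^0(k)\in\mathbb C[W_I]$ which does not depend on $r$. It exists and is continuous in $k\geq 0$, because the one singular term of $B_I$ commutes with $e_s$. Also $\epsilon_s^0(0)=e_s$. Thus $\epsilon_s\mapsto\epsilon_s^0(k)$ is a continuous family of homomorphisms into $\mathbb C[W_I]$, equal to the identity at $k=0$. A central idempotent is isolated among idempotents, so the image of $\epsilon(v)$ is always $\epsilon(1)$. This proves \eqref{eq:face}.

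Now let $q\in\Sigma_\cO(y)$. By Lemma \ref{lemma:quasi} and symmetry, there are unit vectors $f^t=\epsilon(1)f^t$ with $\|(D'(x_I)-q)f^t\|\to0$. For each $t$ and $k$, use \eqref{eq:face} to choose $r$ so that $g=X(x,x_r)f^t$ satisfies
$$\|\epsilon(v)M(x)^{-1}g\|\ge3/4.$$
By Lemma \ref{lemma:M}, the $y$-gradient of $X=X(x,x_r)$ is $ik(D'(x)X-XD'(x_r))$. By the Dyson series, its norm is $O(k/t)$. Moreover $D'(x_r)-D'(x_I)=O(1/t)$. Hence $\|(D'(x)-q)g\|\le\rho(t)$, where $\rho(t)\to0$ and $\rho$ does not depend on $k$.

So $g$ lies within $1/2$ of the span of the finitely many $f_w$ with $|q_w(t)-q|\le2\rho(t)$. Let $k\to\infty$. By Lemma \ref{lemma:adiabatic}, one of these $w$ must satisfy $w\le_{LR}\bc_\cO$. If $t$ is large, Lemma \ref{lemma:trap} gives $Q(w)=q$.
\end{proof}

\subsection{Restriction to Involutions}

When $x=y$, the correspondence has the familiar behavior under inversion.

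\begin{corollary}
Let $x=y$. Then $P(w^{-1})=Q(w)$, and $P(w)=Q(w)$ if and only if $w\sim_Lw^{-1}$. The map $P$ restricts to a bijection from the distinguished involutions in $\bc_\cO$ onto $\Sigma_\cO(x)$.
\end{corollary}

\begin{proof}
Symmetry gives $p_{w^{-1}}(t)=q_w(t)$. The remaining statements follow from Theorem \ref{theorem:main}, since each right cell contains exactly one distinguished involution.
\end{proof}

\end{document}
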